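\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\numberwithin{equation}{section}
\DeclareMathOperator{\var}{var}
\newcommand{\ZZ}{\mathbb{Z}^{2}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Spectral Gap of Lattice Gases]
{The Spectral Gap of 2-D Lattice Gases \\ with Single-Phase Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Glauber dynamics for the hard-core lattice gas on $\ZZ$, and for the
Ising antiferromagnet in a uniform field, with a checkerboard boundary
condition. For every value of the parameters and every subset of an
$N \times N$ box, the spectral gap is at least $N^{-C}$. Thus this boundary
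condition removes the exponential bottleneck throughout the ordered phase. The
proof uses no exact solution, no expansion and no knowledge of the phase
diagram. We also show that such behavior is not automatic in two dimensions:
there is a finite range model with two symmetric ground states whose gap, with a
ground state as boundary condition, is exponentially small at all sufficiently
low temperatures.
\end{abstract}
\maketitle

\section{Introduction and Main Theorem}

Let $\lambda > 0$ and $0 \le \theta \le 1$. Each site $x \in \ZZ$ is occupied
($s_x = 1$) or vacant ($s_x = 0$). Given a finite set $\Lambda$ and the states
of the sites outside it, the Gibbs measure on $\Lambda$ has weights
\begin{equation} \label{E:weight}
  \prod_{x \in \Lambda} \lambda^{s_x}
  \prod_{\langle xy \rangle :\, \{x,y\} \cap \Lambda \neq \emptyset}
  \theta^{s_x s_y}, \qquad 0^0 = 1.
\end{equation}
For $\theta = 0$ this is the hard-core model at fugacity $\lambda$. For
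$\theta > 0$ it is the Ising antiferromagnet at an arbitrary temperature and in
an arbitrary uniform field. We describe configurations by the spins
\[
  \sigma_x = (-1)^{x_1 + x_2}(2 s_x - 1),
\]
and write $\mu_\Lambda^\eta$ for the Gibbs measure with spins $\eta$ outside
$\Lambda$. The plus boundary condition, also called the even boundary
condition, has the even sites occupied and the odd sites vacant. When
$\lambda\theta^2 = 1$, the spins form the zero-field Ising ferromagnet.

In the heat-bath Glauber dynamics, each spin in $\Lambda$ is resampled at rate
one from its conditional law. Let $p_x$ be the conditional probability that
$\sigma_x = +$, and let $\nabla_x f$ be the increase in $f$ when $\sigma_x$ is
changed from $-$ to $+$. The generator and, for $\mu = \mu_\Lambda^\eta$, the
Dirichlet form and the spectral gap are
\begin{gather} \label{E:generator}
  \cL f = \sum_{x \in \Lambda} \bigl(p_x - \one_{\sigma_x = +}\bigr)\nabla_x f, \\
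  \cE_\mu(f) = -\mu(f \cL f), \qquad
  \Delta(\Lambda,\eta) = \inf_f \frac{\cE_\mu(f)}{\var_\mu(f)}. \notag
\end{gather}

For the ferromagnet at low temperature in an $N \times N$ box, the gap depends
strongly on $\eta$. It is exponentially small for the free boundary condition
\cite{Th}. Alexander \cite{Al} showed that deleting $\ell \ge K \log N$ plus
spins at each corner of a plus boundary already forces it below $e^{-c\ell}$.
For the fully plus boundary, equilibrium is expected to be reached in time of
order $N^2$ \cite{Li, FH}. After the superpolynomial bounds of
\cite{Ma, MT, LMST}, Ganguly and Gheissari \cite{GG} recently proved a
polynomial bound at all subcritical temperatures. At the critical temperature a
polynomial bound is due to Lubetzky and Sly \cite{LS}. These two proofs rely on
fine information about the zero-field ferromagnet, namely the
Ornstein--Zernike description of its interface and its critical crossing
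estimates.

Behind this work lies a general expectation, that a boundary condition taken
from a single phase eliminates the slow modes. The hard-core model is a basic
test of it. That model mixes rapidly for $\lambda < 2.538$ \cite{SSSY}. For
$\lambda > 5.37$ it has several Gibbs measures, and the dynamics on a torus is
exponentially slow \cite{BGRT}. A single transition near $3.796$ is
conjectured. For very large $\lambda$ the measure with even boundary condition
can be sampled by cluster expansion \cite{HPR}, but we know of no polynomial
bound for the dynamics at any point of the ordered phase. We confirm the
expectation for the whole family \eqref{E:weight}, and show that in general it
is false.

\begin{theorem} \label{T:main}
  (i) For every $\lambda > 0$ and $\theta \in [0,1]$ there exists $C$ such that
  for all $N \ge 2$ and all nonempty $\Lambda \subset [1,N]^2$,
  \[
    \Delta(\Lambda,+) \ge N^{-C}.
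  \]

  (ii) There is a translation-invariant finite range Hamiltonian on $\ZZ$, with
  a finite spin space, which satisfies the Peierls condition and has exactly two
  ground states, exchanged by a spin flip, and which has the following property.
  For every sufficiently large $\beta$ there exist $c, C > 0$ such that the
  heat-bath dynamics in $[1,N]^2$ at inverse temperature $\beta$, with a ground
  state as boundary condition, has spectral gap at most $Ce^{-cN}$.
\end{theorem}

In (i) the mixing time is polynomial as well, since the smallest positive
probability is at least $e^{-CN^2}$. Fixing the spins to plus one at a time
writes the partition function in terms of marginals of plus measures, each
bounded below. So (i) also gives a fully polynomial randomized approximation
scheme for the partition function with even boundary condition, at every fixed
fugacity. On the line $\lambda\theta^2 = 1$, part (i) recovers the result of
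\cite{GG} and extends it to arbitrary domains. Our exponent depends on the
parameters, and we do not obtain the conjectured order $N^2$.

The proof of (i) starts from a dichotomy, obtained by the methods of
\cite{BD, DST, DT}. Either plus circuits have probability bounded below even
under the minus boundary condition, or both phases have exponentially small
droplets. In the first case we lose only a constant factor per length scale, as
in \cite{LS}, but we use only monochromatic boundary conditions. In the second
case we observe that one increasing function of the dynamics has small Dirichlet
form under many Gibbs measures at once. We then slide an interface across
$\Lambda$, translating it one piece at a time. The idea that, for monotone
dynamics, high-probability estimates along a sequence of domains suffice appears
in \cite{GG}, where it is implemented by censoring.

In (ii) the frozen boundary attracts the domain wall, and an energy cost for
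corners prevents the wall from peeling away. Attraction of a wall by suppressed
fluctuations is discussed in \cite{IST}, and slow coarsening caused by corner
energies, in three dimensions, in \cite{SHS}.

\section{Preliminaries}

In Sections 2 and 3, $c$ and $C$ are positive constants depending only on
$\lambda$ and $\theta$, which may change from line to line. Distances are in the
maximum norm, and $B_n = [-n,n]^2$. A \emph{path} moves between nearest
neighbors, a \emph{$*$-path} may also move diagonally, and clusters are defined
by paths. A rectangle has a plus $*$-crossing in one direction exactly when it
has no minus crossing in the other. Configurations on $\Lambda$ are extended by
the boundary condition.

A configuration is \emph{admissible} if its weight is positive. Vacating a site
preserves admissibility and changes the weight by a bounded factor. Each site is
vacant with conditional probability at least $1/(1+\lambda)$, and a vacant odd
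site is plus.

The probability $p_x$ is an increasing function of the neighboring spins, on all
configurations, admissible or not. Hence the dynamics is monotone, and
$\mu_\Lambda^\eta$ has the FKG property and is stochastically increasing in
$\eta$ (see \cite{BS, GH}). As $\Lambda$ grows, $\mu_\Lambda^+$ decreases to a
measure $\mu^+$, and $\mu_\Lambda^-$ increases to $\mu^-$. A lattice isometry
which preserves parity is a symmetry of the model. One which reverses parity
becomes a symmetry when combined with $\sigma \mapsto -\sigma$.

For $S \subset \Lambda$ there is a coupling of $\sigma' \sim \mu_\Lambda^+$ and
$\sigma \sim \mu_{\Lambda \setminus S}^+$ in which
\begin{equation} \label{E:coupling}
  \sigma \ge \sigma', \quad \text{with equality off the minus clusters of }
  \sigma' \text{ that meet } S.
\end{equation}
To construct it, reveal these clusters and their boundaries one site at a time,
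using the monotone coupling. What remains has the plus boundary condition in both
configurations.

We also use the following \emph{symmetric domain bound}. Let $D$ be the set of
sites inside a simple closed curve formed by four arcs of $*$-paths. Suppose a
parity-reversing isometry exchanges the first and third arcs with the second and
fourth. Put plus spins on the first and third arcs and minus spins on the others,
assigning common endpoints symmetrically. One pair of opposite arcs is always
joined by a $*$-path of its own color, and the two possibilities are equally
likely. So the plus arcs are joined with probability at least $1/2$. In
particular, a square of even side, with plus spins along its left and right sides
and minus spins along the others, has a horizontal plus $*$-crossing with
probability at least $1/2$.

The first lemma is the usual cut-width bound \cite{Ma, BKMP}.

\begin{lemma} \label{L:cutwidth}
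  If $\Lambda$ lies in a box of side $M$, then $\Delta(\Lambda,\eta) \ge e^{-CM}$
  for all $\eta$.
\end{lemma}
\begin{proof}
Number the sites row by row. Join admissible $s$ and $s'$ through the
configurations which equal $s'$ on the first $k$ sites, are vacant on the next
$M$, and equal $s$ on the rest. These are admissible. Exchanging the roles of $s$
and $s'$ gives a second configuration for each $k$. The two determine $(s,s')$ up
to $4^M$ choices, and the product of their weights is at least $e^{-CM}$ times
that of $s$ and $s'$. The canonical path bound gives the lemma.
\end{proof}

The next proof follows Beffara and Duminil-Copin \cite{BD}.

\begin{lemma} \label{L:rsw}
  Let $n$ be even. Let $\mu$ be either $\mu^+$ or the maximal Gibbs measure on the
  strip $\mathbb{Z} \times [-n+1,2n]$ with plus spins below and minus spins above.
  For every interval $I$, the rectangle $I \times [1,n]$ has a horizontal plus
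  $*$-crossing with $\mu$-probability at least $c^{1 + |I|/n}$.
\end{lemma}
\begin{proof}
Vacant odd sites in two adjacent rows form a crossing, so we may assume
$n \ge 100$. For even $a$, let $h(a)$ and $v(a)$ be the probabilities of
horizontal and vertical plus $*$-crossings of $I \times [1,n]$ when $|I| = a$.
They do not depend on the position of $I$, because $\mu$ is invariant under
reflection in any column. Reflection in the line $x_2 = (n+1)/2$, combined with
the spin flip, maps $\mu$ to a measure which it dominates. Therefore
$h(a) + v(a) \ge 1$. Prolonging a crossing by two vacant odd sites shows that
$h(a+2) \ge (1+\lambda)^{-2}h(a)$.

We first find $a \ge n/4$ with $\min(h(a),v(a)) \ge c$. Let
$a_0 = 2\lfloor n/6 \rfloor$, and suppose $v(a_0) \ge 1/2$. With probability at
least $1/4$, the first $a_0$ and the last $a_0$ columns of $[1,n]^2$ both contain
vertical plus $*$-crossings. Condition on the leftmost and rightmost crossings.
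The law between them dominates that in the symmetric bound for the square, so
they are joined with probability at least $1/2$. Thus $h(a_0) \ge 1/8$, and we
take $a = a_0$. If instead $v(a_0) < 1/2$, take the first even $a > a_0$ with
$h(a) < 1/2$. If there is no such $a$, the lemma already holds.

Let $R_2$ be a rectangle of width $a$, and let $\rho$ be the reflection in its
vertical axis, which reverses parity. Let $R_1$ be the rectangle of width $a$
immediately to the left of this axis. After reflecting the picture in a column if
necessary, $R_2$ has, with probability at least $v(a)/2$, a vertical plus
$*$-crossing which starts on the bottom row to the left of the axis. Condition on
the rightmost such crossing $\gamma_2$, and on the highest horizontal plus
$*$-crossing $\gamma_1$ of $R_1$. By FKG both exist with probability at least $c$.

Suppose $\gamma_1$ and $\gamma_2$ do not touch. Then the curve $\gamma_2$ meets
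$\rho\gamma_1$. Let $\alpha$ be the piece of $\gamma_2$ which ends at the first
such meeting and begins at the last preceding crossing of the axis. Pieces of
$\gamma_1, \rho\alpha, \alpha, \rho\gamma_1$ bound a symmetric domain $D$ lying
below $\gamma_1 \cup \rho\gamma_1$. The sites of $D$ to the left of $\gamma_2$
have not been examined. Their boundary lies on $\gamma_1 \cup \gamma_2$, which is
plus, or on $\rho\gamma_1 \cup \rho\alpha$. So their law dominates that in the
symmetric bound for $D$, and a plus $*$-path joins $\gamma_1$ to $\gamma_2$ in
$R_1 \cup R_2$ with probability at least $1/2$.

Adding a horizontal crossing of $R_2$ and using FKG, we cross $R_1 \cup R_2$ with
probability at least $c$. So $h(a') \ge c$ for an even $a' \ge 3a/2 - 1$. Such
crossings, overlapping in $a$ columns, are glued by vertical crossings, and FKG
completes the proof.
\end{proof}

\begin{lemma} \label{L:push}
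  Consider a rectangle of width $\ell$ and height $\ell' \le \ell$, with plus spins
  along its left, right and bottom sides and arbitrary spins along the top. For
  $24 \le t \le \ell'$, the top $t$ rows contain a horizontal plus $*$-crossing with
  probability at least $c^{\ell/t}$.
\end{lemma}
\begin{proof}
Suppose there is a crossing within depth $t'$ of the top, where
$24 \le t' \le \ell + 1$ and the bottom boundary counts as a crossing. Condition
on the lowest one. Choose an even $n$ with $t' \le 3n < t' + 6$. Above the
crossing, the law dominates the strip measure of Lemma \ref{L:rsw}, placed so
that the top sides coincide. Hence with conditional probability at least
$c^{\ell/t'}$ there is a crossing within depth $2n \le 5t'/6$. Iterate; the
exponents form a geometric series.
\end{proof}

Let $O_n(z)$ be the event that $z + (B_{2n} \setminus B_n)$ contains a plus
$*$-circuit around $z$, and let
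\[
  q_n = \mu^-_{B_{10n}}\bigl(O_n(0)\bigr).
\]
By Lemma \ref{L:rsw} and FKG, $\mu^+(O_n(z)) \ge c$. The following
renormalization is modeled on \cite{DST, DT}.

\begin{proposition} \label{P:dichotomy}
  One of the following holds.
  \begin{itemize}
  \item[(U)] $\inf_n q_n > 0$.
  \item[(E)] For all $x$ and $t$, the $\mu^+$-probability that a minus $*$-path from
    $x$ reaches distance $t$ is at most $Ce^{-ct}$.
  \end{itemize}
\end{proposition}
\begin{proof}
Let $n \ge 24$, $N \ge 48n$ and $k = \lfloor N/48n \rfloor$. Put
$\nu = \mu^-_{B_{10N}}$, $z_i = (24ni,0)$ and $A = \bigcap_{|i| \le k} O_n(z_i)$.
Inside the outermost circuit witnessing $O_N(0)$ the law dominates $\mu^+$, so
$\nu(A) \ge c^{k} q_N$.

Condition on the spins in the boxes $z_i + B_{2n}$, which determine $A$. Apply
Lemma \ref{L:push}, with the colors exchanged, above and below these boxes. With
probability at least $c^k$, each of the bands $2n < \pm x_2 \le 3n$ contains a
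minus $*$-crossing of $B_{10N}$. Condition on the outermost two. Next to each box
$z_i + B_{2n}$, on its left and on its right, place a square of side $6n+2$
covering the rows $|x_2| \le 3n$. Whatever the spins outside such a square, the
symmetric bound shows that with probability at least $1/2$ no plus path crosses it
horizontally between the two minus crossings. If this happens for all the squares,
each annulus $z_i + (B_{10n} \setminus B_{2n})$ contains a minus $*$-circuit.

On the other hand, given all spins outside $z_i + B_{10n}$, such a circuit occurs
together with $O_n(z_i)$ with probability at most $q_n$. These boxes are disjoint,
so
\[
  q_N \le (Cq_n)^{2k+1},
\]
with $C$ independent of $n$. Each $q_n$ is positive. So if (U) fails we can choose
$n \ge 24$ with $Cq_n \le 1/2$, and then $q_N \le Ce^{-cN}$ for all $N$.

Let $a_r$ be the maximum, over $x,y \in B_{2r}$ with $|x-y| \ge r/4$, of the
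$\mu^-_{B_{2r}}$-probability that a plus $*$-path joins $x$ to $y$. This
connection, together with its reflection in the row or column through $y$, joins
$x$ to a site displaced along an axis by an even amount between $r/2$ and $8r$.
A bounded number of translates and diagonal reflections of the resulting
connection form a circuit in $B_{200r} \setminus B_{100r}$. Monotonicity and FKG
give $q_{100r} \ge a_r^C$, so $a_r \le Ce^{-cr}$.

Under $\mu^-_{B_{2r}}$ there is therefore a minus $*$-circuit in
$B_r \setminus B_{r/2}$, except with probability $Ce^{-cr}$. For increasing events
$A'$ depending on $B_{r/2}$, it follows that
$\mu^-_{B_{2r}}(A') \le \mu^-_{B_r}(A') + Ce^{-cr}$. Let $A'$ be the event that a
plus $*$-path from $x \in \{0,e_1\}$ reaches distance $t$. Summing over
$r = 4t, 8t, \dots$ gives $\mu^-(A') \le Ct\,a_{2t} + Ce^{-ct}$. This is (E), by
symmetry.
\end{proof}

Under (U), infinitely many plus circuits surround the origin $\mu^-$-a.s., so
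$\mu^- = \mu^+$. Under (E), plus spins percolate for $\mu^+$ and not for $\mu^-$.
Thus (E) describes exactly the ordered phase.

\section{Proof of Theorem \ref{T:main}$(i)$}

Let $\Lambda \subset [1,N]^2$. By Lemma \ref{L:cutwidth} we may assume $N$ is
large.

\medskip
\emph{Case 1. Suppose (U) holds.} Let $q = \inf_n q_n$. Let $T(N)$ be the supremum
of $1/\Delta(\Lambda',+)$ over all subsets $\Lambda'$ of boxes of side at most
$N$. By symmetry, the minus boundary condition gives the same supremum. We show
that
\begin{equation} \label{E:recursion}
  T(N) \le C\,T(2N/3),
\end{equation}
which implies $T(N) \le N^C$.

Write $\pi = \mu_\Lambda^+$ and $n = \lfloor N/400 \rfloor$. Cover $[1,N]^2$ by a
bounded number of boxes $z + B_n$ with $z$ even, and let $G_0$ be the intersection
of the events $O_n(z)$. On $G_0$ all minus clusters have diameter at most $N/100$.
By FKG, $\mu^+_{\Lambda'}(G_0) \ge c$ for every $\Lambda'$.

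The proof of the next lemma uses the dynamics restricted to an increasing set, as
in \cite{DM}.

\begin{lemma} \label{L:hardy}
  For all $g$, $\ \pi(g^2) \le C\,T(N/10)\,\cE_\pi(g) + C\pi(g^2;G_0)$.
\end{lemma}
\begin{proof}
Let $T_0 = T(N/10)$. Fix $z$ and let $O = O_n(z)$. Let $Y$ be the dynamics in
$z + B_{10n}$ with minus boundary condition, started from all minus, and let $\mu$
be its stationary measure. Since $\mu(O) \ge q$, we have
$q\,\mu(h)^2 \le 2\var_\mu(h) + 2\mu(h^2;O)$ for all $h$, and so
\[
  \frac{q}{3T_0}\,\mu(h^2) \le \cE_\mu(h) + \frac{1}{T_0}\,\mu(h^2;O).
\]
By the Feynman--Kac formula, $E\exp\bigl(-T_0^{-1}\int_0^t \one_O(Y_u)\,du\bigr)$
decays exponentially at rate at least $q/3T_0$.

Let $A$ be a nonempty increasing event. Let $X$ be the dynamics for $\pi$ with all
moves out of $A$ rejected. It is reversible for $\pi(\cdot \mid A)$. Only flips
from plus to minus are rejected, so from any starting point the monotone coupling
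keeps $X \ge Y$ on $z + B_{10n}$. Since $O$ is increasing, the same expectation
for $X$ decays at least as fast, from every starting point. This bounds the top
eigenvalue of the Feynman--Kac operator of $X$, and gives
\[
  \frac{q}{3T_0}\,\pi(g^2;A) \le \cE_\pi(g) + \frac{1}{T_0}\,\pi(g^2;A \cap O).
\]
Apply this to each $z$ in turn, with $A$ the intersection of the preceding events.
\end{proof}

Let $S_1 = \{x \in \Lambda : x_1 > 0.6N\}$ and
$S_2 = \{x \in \Lambda : x_1 \le 0.4N\}$. Let $\cC_i$ be the union of the minus
clusters meeting $S_i$, and let $R_i$ be conditional expectation given $\cC_i$.
Given $\cC_i$, the undetermined spins have a plus measure on a subset of
$\Lambda \setminus S_i$. Let $T'$ be the largest inverse gap of a plus measure on a
subset of $\Lambda \setminus S_1$ or of $\Lambda \setminus S_2$. Then, in
$L^2(\pi)$,
\begin{equation} \label{E:blocks}
  \|f - R_i f\|^2 \le T' \cE_\pi(f).
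\end{equation}

Let $G \supset G_0$ be the event that no minus cluster meets both $S_1$ and $S_2$.
It is determined by either $\cC_i$. So $P = R_1R_2R_1$ is a reversible Markov
kernel on $G$. We check that it satisfies Doeblin's condition.

Start anywhere in $G$. After the first step, with probability at least $c$, all
resampled clusters have diameter at most $N/100$. In that case the second step
samples $\mu^+_{\Lambda \setminus S}$ for some $S \subset \{x_1 \le 0.42N\}$.
Couple this sample to $\sigma' \sim \pi$ as in \eqref{E:coupling}. If
$\sigma' \in G_0$, the new $\cC_1$ equals $\cC_1(\sigma')$. The third step depends
only on $\cC_1$. Hence $P(\sigma,\cdot)$ is bounded below, for all $\sigma \in G$,
by a single measure of mass $c$.

Put $a = \pi(f \mid G)$ and $g = (f-a)\one_G$. Then $\|Pg\| \le (1-c)\|g\|$, so
\[
  c\|g\| \le \|g - Pg\| \le 2\|f - R_1 f\| + \|f - R_2 f\|.
\]
With \eqref{E:blocks} and Lemma \ref{L:hardy} applied to $f - a$, this gives
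$1/\Delta(\Lambda,+) \le C(T(N/10) + T')$. Repeating the argument in the vertical
direction, for the domains defining $T'$, gives $T' \le CT(2N/3)$. This proves
\eqref{E:recursion}.

\medskip
\emph{Case 2. Suppose (E) holds.} By monotonicity and symmetry, (E) holds for the
plus measure in any domain, and for the minus measure with the colors exchanged.
By \eqref{E:coupling}, when a set $S$ is removed from such a domain, the two
measures can be coupled to agree at all distances greater than $r$ from $S$, except
with probability $C|S|e^{-cr}$. They agree at any one such site except with
probability $Ce^{-cr}$.

Let $W \in \{N+1,N+2\}$ be even, and let
\[
  H = N^2, \qquad \overline V = [0,W] \times [-H,H], \qquad m = \lceil K \log N \rceil,
\]
with $K$ large, to be specified. Let $V \supset \Lambda$ be the interior of
$\overline V$, and call $\overline V \setminus V$ the \emph{frame}. Let $\cL$ and
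$P_t$ be the generator and semigroup in $\Lambda$ with plus boundary condition,
acting on all of $\{-,+\}^\Lambda$. Let $g$ be the fraction of plus spins in
$\Lambda$. For $T$ to be specified, put
\[
  \phi = \frac{1}{T}\int_0^T P_t g\,dt.
\]
Then $\phi$ is increasing, $0 \le \phi \le 1$ and $|\cL\phi| \le 1/T$. We regard
$\phi$ also as a function of configurations on larger sets.

Write $a \approx b$ if $|a-b| \le N^C(e^{-cm} + e^{Cm}T^{-1/2})$, with constants
independent of $K$ and $T$. This relation survives a polynomial number of steps. We
will show that
\begin{equation} \label{E:goal}
  \phi(+) \approx \phi(-),
\end{equation}
where $\pm$ denote the constant configurations. Choosing first $K$ and then $T$, a
large power of $N$, we get $\phi(+) - \phi(-) \le 1/4N^2$. The difference
$P_tg(+) - P_tg(-)$ is nonincreasing in $t$. So under the monotone coupling all
initial states coalesce by time $T$ with probability at least $3/4$, and
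$\Delta(\Lambda,+) \ge 1/T$, as required.

\begin{lemma} \label{L:energy}
  Let $\nu = \mu_{V'}^\eta$, where either (a) $V' \supset \Lambda$, or (b)
  $\eta \equiv -$, or (c) $V' \subset \Lambda$ and $\eta \equiv +$. Then
  $\cE_\nu(\phi) \le 1/T$.

  Consequently, let $\sigma,\sigma'$ be random configurations which, on an event $A$,
  agree outside a random box of side $Cm$ meeting $\overline V$. If their laws
  restricted to $A$ are both at most $N^Ce^{Cm}\nu$, then
  $E(|\phi(\sigma) - \phi(\sigma')|;A) \approx 0$.
\end{lemma}
\begin{proof}
Compare the generator $\cL_\nu$ of $\nu$ with $\cL$ term by term in
\eqref{E:generator}, using $\nabla_x\phi \ge 0$. The probabilities $p_x$ for
$\cL_\nu$ are no larger than those for $\cL$. In case (b) the terms missing from
$\cL_\nu$ are at minus sites, and are nonnegative. So in cases (a) and (b),
$\cL_\nu\phi \le \cL\phi \le 1/T$ on the support of $\nu$, and
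\[
  \cE_\nu(\phi) = \nu\bigl((1-\phi)\cL_\nu\phi\bigr) \le 1/T.
\]
In case (c) the probabilities agree and the missing terms are nonpositive. So
$\cL_\nu\phi \ge -1/T$, and $\cE_\nu(\phi) = -\nu(\phi\cL_\nu\phi) \le 1/T$.

For a box $B$, let $\phi_B$ be the conditional $\nu$-expectation of $\phi$ given the
spins outside $B$. By Lemma \ref{L:cutwidth}, $\nu|\phi - \phi_B| \le e^{Cm}T^{-1/2}$.
If $\sigma$ and $\sigma'$ agree outside $B$, then
\[
  |\phi(\sigma) - \phi(\sigma')| \le |\phi - \phi_B|(\sigma) + |\phi - \phi_B|(\sigma').
\]
Take expectations and sum over $B$.
\end{proof}

For $x \in V'$, the measure $\mu^\pm_{V' \setminus x}$ is $\mu^\pm_{V'}$ conditioned
on an event of probability at least $c$. The two can be coupled to agree outside
$x + B_m$, except with probability $Ce^{-cm}$. Remove the sites of $V$ one at a
time, those outside $\Lambda$ first. Lemma \ref{L:energy} applies at each step, and
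gives
\begin{equation} \label{E:ends}
  \phi(-) \approx \mu_V^-(\phi), \qquad \phi(+) \approx \mu_V^+(\phi).
\end{equation}
It remains to pass from $\mu_V^-$ to $\mu_V^+$.

For even $k,k'$, let $\nu_{k,k'}$ be the Gibbs measure on $V$ for the following
frame. It is minus on the bottom row, on the left column up to height $k$ and on the
right column up to height $k'$, and plus elsewhere. At each change of sign both
sites are vacant, so the frame is admissible. Let $w$ be the product of the factors
in \eqref{E:weight} over all sites and edges of $\overline V$, and let $Z_{k,k'}$ be
the total weight with this frame.

The \emph{interface} of a configuration is the path of dual edges which starts
between $(0,k)$ and $(0,k+1)$, keeps plus spins on its left and minus spins on its
right, and turns right whenever it has a choice. It ends between $(W,k')$ and
$(W,k'+1)$. We allow interfaces of inadmissible configurations. So an interface is
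any dual path in $\overline V$ between these two edges which repeats no edge and
turns right at each vertex that it visits twice.

Let $\eta^\gamma$ be plus above $\gamma$ and minus below. The interface equals
$\gamma$ exactly when $\sigma = \eta^\gamma$ on the set $F(\gamma)$ consisting of the
endpoints of the edges crossed by $\gamma$ and, at each left turn, the fourth site
around that vertex. Let $Z(\gamma)$ be the total weight of these configurations,
omitting any zero factors of edges crossed by $\gamma$. Let $Q_\gamma$ be the
corresponding probability measure. It is the product of a plus measure above $\gamma$
and a minus measure below. If $\gamma$ is the interface of an admissible
configuration, it has $\nu_{k,k'}$-probability $Z(\gamma)/Z_{k,k'}$, and $Q_\gamma$ is
the conditional law.

Call $x$ \emph{wrong} if $\sigma_x \ne \eta^\gamma_x$. Sites off $F(\gamma)$ on opposite
sides of $\gamma$ are never $*$-adjacent. So by (E),
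\begin{equation} \label{E:wrong}
  Q_\gamma(\text{a $*$-path of wrong sites from $x$ reaches distance } t) \le Ce^{-ct}.
\end{equation}

Suppose $\gamma$ consists of three consecutive paths $\gamma_1,\kappa,\gamma_2$. Let
$A(\gamma_1,\gamma_2)$ be the event that the interface begins with $\gamma_1$ and ends
with $\gamma_2$. It prescribes the spins on a subset of $F(\gamma)$. Assume that these
spins, together with the frame, violate no hard-core constraint. The other sites of
$F(\gamma) \cap V$ lie next to $\kappa$. To \emph{repair} a sample from $Q_\gamma$ is to
vacate those sites. The result is an admissible configuration in
$A(\gamma_1,\gamma_2)$. Conversely, a configuration in $A(\gamma_1,\gamma_2)$ becomes one
counted in $Z(\gamma)$ when we set those sites to $\eta^\gamma$ and vacate their
neighbors in $V \setminus F(\gamma)$. Both maps alter only $O(|\kappa|+1)$ specified
sites. Hence, for every event $A'$ depending only on sites at distance more than $3$
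from $\kappa$,
\begin{equation} \label{E:finiteenergy}
  C^{-|\kappa|-1} Z(\gamma)Q_\gamma(A') \le w\bigl(A' \cap A(\gamma_1,\gamma_2)\bigr)
  \le C^{|\kappa|+1} Z(\gamma)Q_\gamma(A').
\end{equation}

Given a box $B$ of dual vertices meeting an interface $\gamma$, let $\gamma_1$ be the
part of $\gamma$ up to its first vertex in $B$, and $\gamma_2$ the part from its last
vertex in $B$. Let $\gamma^B$ be the interface obtained by joining them with a shortest
path in $B$. Here and below, connecting paths are chosen by a fixed rule.

Call $\gamma$ \emph{good} if each of its subarcs, with endpoints $u$ and $v$ say, has
diameter at most $K_1(|u-v| + m)$.

\begin{lemma} \label{L:good}
  If $K_1 = K_1(\lambda,\theta)$ is large enough, the interface is good except with
  $\nu_{k,k}$-probability $N^Ce^{-m}$.
\end{lemma}
\begin{proof}
Suppose a subarc violates the condition, and let $B$ be a box of side $r = |u-v|$
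containing its endpoints. The part of $\gamma$ between $\gamma_1$ and $\gamma_2$ then
contains an arc of diameter at least $K_1(r+m)/3$ lying at distance more than $5$ from
$B$. The edges of this arc separate opposite spins and do not belong to $\gamma^B$. So
each has an adjacent site which is wrong relative to $\gamma^B$, and these sites form a
$*$-path. By \eqref{E:finiteenergy} and \eqref{E:wrong}, such a $*$-path has conditional
probability at most $C^{r+1}N^Ce^{-cK_1(r+m)}$, given $\gamma_1$ and $\gamma_2$. Take
$K_1$ large and sum over $B$.
\end{proof}

From now on $|k| \le H/4 + 2$. A good interface stays within distance
$K_1(W+1+m) \le H/10$ of height $k$. For an even $k_0$ within $2$ of $H/4$, it is
therefore far above $\Lambda$ under $\nu_{k_0,k_0}$, and far below $\Lambda$ under
$\nu_{-k_0,-k_0}$. By \eqref{E:coupling},
\[
  \nu_{k_0,k_0}(\phi) \approx \mu_V^-(\phi), \qquad
  \nu_{-k_0,-k_0}(\phi) \approx \mu_V^+(\phi).
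\]
In view of \eqref{E:ends}, the goal \eqref{E:goal} will follow once we prove, for each
$k$,
\begin{equation} \label{E:slide}
  \nu_{k,k}(\phi) \approx \nu_{k+2,k+2}(\phi).
\end{equation}

Let $\gamma$ be a good interface for $\nu_{k,k}$, with inner vertices $z_1,\dots,z_J$.
Fix $j$, and let $B$ be the box of radius $3K_1m$ about $z_j$. The paths $\gamma_1$ and
$\gamma_2$ determined by $B$ are at distance more than $m$ from each other. Indeed, any
arc from one to the other contains $z_j$ and a vertex at distance $3K_1m$ from $z_j$.

Let $\gamma^j$ consist of $\gamma_1$, a connecting path, and $\gamma_2 + 2e_2$. The
connecting path can be chosen simple, of length at most $Cm$, and disjoint from the two
parts except at its ends: from each end move vertically into $B \cap (B+2e_2)$, and join
up there. Then $\gamma^j$ is an interface for the frame $(k,k+2)$. Since the two parts are
far apart and the shift preserves parity, the spins they prescribe violate no constraint.
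Put $\gamma^0 = \gamma + 2e_2$ and $\gamma^{J+1} = \gamma$. By goodness, $\gamma^j$ and
$\gamma^{j+1}$ differ only within a box of side $Cm$, and hence so do their sign
configurations.

\begin{lemma} \label{L:weights}
  Provided $K$ is large, for good $\gamma$ and $1 \le j \le J$,
  \[
    Z(\gamma + 2e_2) = \bigl(1 + O(e^{-m})\bigr)Z(\gamma), \qquad
    Z(\gamma^B) \le e^{Cm}Z(\gamma^j).
  \]
\end{lemma}
\begin{proof}
Let $\xi$ be any interface lying in $|x_2| \le H/2$. Order the sites row by row. Let
$p(x,\xi)$ be the $Q_\xi$-probability that $\sigma_x = \eta^\xi_x$, given that
$\sigma = \eta^\xi$ at all earlier sites. Then $Z(\xi)$ is the weight of $\eta^\xi$,
with zero factors omitted, divided by $\prod_x p(x,\xi)$. Splitting each edge factor
between its endpoints, we obtain $\log Z(\xi) = \sum_x u(x,\xi)$ with bounded terms.

Each $p(x,\xi)$ is either $1$ or a marginal of a monochromatic measure, and it is at least
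$c$. So $u(x,\xi)$ is determined up to $Ce^{-cr}$ by $\eta^\xi$ and the frame within
distance $r$ of $x$. In particular, up to errors $Ce^{-cH}$, the terms with $|x_2| > 3H/4$
do not depend on $\xi$, and the others equal their values in the infinite strip
$[0,W] \times \mathbb{Z}$.

In the infinite strip, group the sites into dominoes $D = \{x,x+e_2\}$ with $x_2$ even.
Translation by $e_2$, combined with the spin flip, is a symmetry preserving the order. So
the sum of $u$ over $D$ takes the same value for $\eta \equiv +$ as for $\eta \equiv -$.
Let $U(D,\xi)$ be the sum of $u(\cdot,\xi)$ over $D$, minus this value. Then
\[
  \log Z(\xi) = \text{const} + \sum_D U(D,\xi) + O(N^Ce^{-cH}).
\]
Moreover, $U(D+2e_2,\xi+2e_2) = U(D,\xi)$, which gives the first assertion. If $\xi$ and
$\xi'$ have the same oriented edges within distance $r$ of $D$, then
$|U(D,\xi) - U(D,\xi')| \le Ce^{-cr}$. If $\xi$ has no edges there, then
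$|U(D,\xi)| \le Ce^{-cr}$.

Now compare the sums for $\gamma^B$ and $\gamma^j$. Match each domino within distance $m/4$
of $\gamma_1$ with itself, and each domino $D$ within distance $m/4$ of $\gamma_2$ with
$D + 2e_2$. Let $r(D)$ be the distance from $D$ to the two connecting paths. Each matched
difference, and each unmatched term, is at most $Ce^{-c\min(r(D),m)}$ in absolute value.
The connecting paths have length at most $Cm$, so the total is at most
$Cm + N^Ce^{-cm} \le Cm$.
\end{proof}

We now prove \eqref{E:slide}. Let $\nu$ be the Gibbs measure obtained from $\nu_{k,k}$ by
freeing the four frame sites at heights $k+1$ and $k+2$, with all sites outside
$\overline V$ vacant. Its total weight is at most $C\min(Z_{k,k},Z_{k+2,k+2})$, and Lemma
\ref{L:energy}(a) applies to it.

Sample $\gamma$ from $\nu_{k,k}$. If $\gamma$ is good, then for $0 \le j \le J+1$ sample
from $Q_{\gamma^j}$, repair the sample when $1 \le j \le J$, and call the result $\sigma^j$.
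On each side of the interface, the domains for $Q_{\gamma^j}$ and $Q_{\gamma^{j+1}}$ differ
only within a box of side $Cm$. Apply \eqref{E:coupling} with this box removed from both.
We can then couple $\sigma^j$ and $\sigma^{j+1}$ to agree outside a larger box of side $Cm$,
except with probability $N^Ce^{-cm}$.

The law of $\sigma^{J+1}$ is $\nu_{k,k}$ restricted to good interfaces. The shift by $2e_2$
is a bijection between the good admissible interfaces of $\nu_{k,k}$ and of
$\nu_{k+2,k+2}$. So by Lemmas \ref{L:good} and \ref{L:weights}, the law of $\sigma^0$ is at
most $2\nu_{k+2,k+2}$, and is within $N^Ce^{-m}$ of $\nu_{k+2,k+2}$ in total variation. Both
laws are at most $C\nu$.

For the intermediate laws, fix $j$, the box $B$ and the pair $(\gamma_1,\gamma_2)$, which
together determine $\gamma^j$. By \eqref{E:finiteenergy} and Lemma \ref{L:weights}, the
interfaces $\gamma$ giving these data have total weight at most
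\[
  w\bigl(A(\gamma_1,\gamma_2)\bigr) \le e^{Cm}Z(\gamma^B) \le e^{Cm}Z(\gamma^j).
\]
Repairing is at most $e^{Cm}$-to-one, and changes weights by a factor of at most $e^{Cm}$.
So these data contribute at most $e^{Cm}w(\omega)/Z_{k,k}$ to the probability that
$\sigma^j = \omega$. Given $B$, the configuration $\omega$ determines $(\gamma_1,\gamma_2)$.
Indeed, $\gamma_1$ is the part of its interface up to the first visit to $B$, and
$\gamma_2 + 2e_2$ is the part from the last visit to $B + 2e_2$. Summing over $B$, we see
that on the event that $\gamma$ is good and $j \le J$, the law of $\sigma^j$ is at most
$N^Ce^{Cm}\nu$.

Lemma \ref{L:energy} now applies to each consecutive pair $\sigma^j,\sigma^{j+1}$. There are
at most $N^C$ values of $j$, so \eqref{E:slide} follows. This completes the proof of Theorem
\ref{T:main}(i).

\section{Proof of Theorem \ref{T:main}$(ii)$}

The spin at $x$ consists of a sign $\sigma_x$ and four bits $\tau_{xy} \in \{0,1\}$, one for
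each neighbor $y$. With $P$ ranging over the unit squares of the lattice, let
\[
  \mathcal{H} = \sum_{\langle xy \rangle} (1 + \tau_{xy} + \tau_{yx})\one_{\sigma_x \ne \sigma_y}
  + 2\sum_P \one_{\prod_{x \in P}\sigma_x = -1} + \sum_x \sum_{y \sim x} \tau_{xy}.
\]
All terms are nonnegative integers. They all vanish only when $\sigma$ is constant and
$\tau \equiv 0$. So there are two ground states, and the Peierls condition holds. Let $\mu$ be
the Gibbs measure in $\Lambda = [1,N]^2$ at inverse temperature $\beta$, with
$\sigma \equiv +$ and $\tau \equiv 0$ outside. We exhibit a bottleneck by a contour
transformation, in the manner of \cite{Th}.

Let $E(\sigma)$ be the set of dual edges separating opposite signs, and let $\Gamma_0$ be the
ring of $4N$ dual edges around $\Lambda$. A \emph{corner} of an edge set is a vertex at which
it has exactly two edges, and these are perpendicular. The corners of $E(\sigma)$ are the
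centers of the squares $P$ with product $-1$. Suppose $E(\sigma)$ has $b$ edges on the ring,
$n$ other edges and $k$ corners. Summing out $\tau$ gives $\sigma$ the weight
\begin{equation} \label{E:effective}
  (e^{-\beta}r)^{b}\,(e^{-\beta}r^2)^{n}\,e^{-2\beta k}, \qquad
  r = \frac{1 + e^{-2\beta}}{1 + e^{-\beta}} < 1,
\end{equation}
because an edge of the ring has only one of its two bits inside $\Lambda$.

Decompose $E(\sigma)$ into closed polygons, going straight through vertices of degree four.
Let $\Gamma$ be the union of the polygons which contain an edge of the ring. The other polygons
do not touch the ring. Write $n(\Gamma)$ and $k(\Gamma)$ for the numbers of non-ring edges and
of corners of $\Gamma$.

The set $\Gamma$ can be encoded as follows. Record whether a fixed ring edge is present. Go
around the ring, recording at each vertex whether an edge leaves it inward. Then follow each
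excursion from the ring once, recording straight, left or right at each vertex until it
returns. This uses at most $4N + n(\Gamma)$ letters, and each letter other than ``no'' or
``straight'' marks a different corner. Hence
\begin{equation} \label{E:count}
  \sum_{\Gamma :\, n(\Gamma) = n} t^{k(\Gamma)} \le 2(1+2t)^{4N+n}, \qquad 0 < t \le 1.
\end{equation}

Let $D = \{b \ge 15N/4\}$. Deleting $\Gamma$ increases the weight \eqref{E:effective} by a
factor of at least $e^{\beta(b + n(\Gamma))}$. So \eqref{E:count} with $t = 1$ gives
$\mu(D) \le 1/2$ for large $\beta$.

On $D$ we have
\begin{equation} \label{E:length}
  b + n(\Gamma) \ge 4N.
\end{equation}
To see this, consider the sign configuration whose edge set is $\Gamma$. If each row and column
of $\Lambda$ contains a minus sign, then each is crossed at least twice by $\Gamma$, and
\eqref{E:length} holds. Otherwise some row, say, is entirely plus. At least $3N/4$ columns have
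minus signs at both ends, and each of them is crossed by two non-ring edges. So
\eqref{E:length} holds again.

Let $\partial D$ be the set of configurations from which one update can leave $D$. An update
changes $b$ by at most $2$. So for $N \ge 16$, \eqref{E:length} gives $n(\Gamma) \ge N/8$ on
$\partial D$. Replacing $\Gamma$ by $\Gamma_0$ produces a configuration $\sigma' \in D$. By
\eqref{E:effective} and \eqref{E:length}, the ratio of the weight of $\sigma$ to that of
$\sigma'$ is
\[
  (e^{-\beta}r)^{b + n(\Gamma) - 4N}\,r^{n(\Gamma)}\,e^{-2\beta(k(\Gamma)-4)}
  \le e^{8\beta}\,r^{n(\Gamma)}\,e^{-2\beta k(\Gamma)}.
\]
The pair $(\sigma',\Gamma)$ determines $\sigma$. Therefore, by \eqref{E:count},
\[
  \frac{\mu(\partial D)}{\mu(D)} \le 2e^{8\beta}\sum_{n \ge N/8}
  \bigl(r(1 + 2e^{-2\beta})^{33}\bigr)^{n}.
\]
Since $r = 1 - e^{-\beta} + O(e^{-2\beta})$, the ratio of this geometric series is less than
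one for large $\beta$. Taking $f = \one_D$ in the variational formula, we conclude that the gap
is at most
\[
  \frac{N^2\mu(\partial D)}{\mu(D)(1 - \mu(D))} \le Ce^{-cN},
\]
with $c$ and $C$ depending on $\beta$. This proves Theorem \ref{T:main}(ii).

\end{document}
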